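\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=false]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{rema}[prop]{Remark}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bT{{\mathbb T}}
\def\bZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cO{{\mathcal O}}
\def\rH{{\mathrm H}}
\def\Aut{\mathrm{Aut}}
\def\Cr{\mathrm{Cr}}
\def\IJ{\mathrm{IJ}}
\def\JJ{\mathrm{J}}
\def\vol{\mathrm{vol}}

\title[Stable linearizability and Burnside invariants]{Stable linearizability and localized Burnside invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
For all $m\ge 2$ and $n\ge 5$, the Cremona group $\Cr_n$ contains elements of order $m$ that are stably linearizable but not linearizable; for even $m$, it suffices that $n\ge 3$. Every finite group that is not perfect has actions of this kind on rational varieties.
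\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

The starting point of this note is \cite{KTT}, where Kresch, Tanimoto, and Tschinkel localize the Burnside formalism of \cite{BnG} at a curve and combine it with the intermediate Jacobian. They obtain obstructions to linearizability for small cyclic groups acting on threefolds, including some first found with atoms \cite{CKK}.

Let a finite group $G$ act faithfully on a rational variety $X$ of dimension $n$, over $\bC$. Up to conjugation, this is an embedding of $G$ into the Cremona group $\Cr_n$. The action is \emph{linearizable} if $X$ is equivariantly birational to $\bP(V)$, for a representation $V$. It is \emph{stably linearizable} if some $X\times\bP^r$ is linearizable, with trivial action on $\bP^r$. The equivariant Zariski problem asks when these notions differ, see \cite{Pro}.

They are known to differ for a number of noncyclic groups, beginning with $\bZ/2\bZ\times\mathfrak S_3$ \cite{Isk}, \cite{LPR}; recent examples can be found in \cite{KT-notions} and \cite{TZ}. For subgroups of prime order of $\Cr_2$ they coincide \cite{BP}, and all elements of prime order $p\ge 7$ in $\Cr_2$ are linearizable \cite{BB}. In higher rank, Popov used the stably rational nonrational threefolds of \cite{BCSS}, \cite{SB} to separate the two notions for tori and for elements of \emph{infinite} order \cite{Pop}. His obstruction is the nonrationality of the field of invariants, and it vanishes for the finite subgroups of these tori.

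We show that the two notions differ for every nontrivial finite cyclic group, in a dimension independent of the group.

\begin{theo}
\label{thm:cyclic}
Let $m\ge 2$. Assume that $n\ge 5$, or that $m$ is even and $n\ge 3$. Then $\Cr_n$ contains uncountably many conjugacy classes of cyclic subgroups of order $m$ that are not linearizable and become linearizable in $\Cr_{n+2}$.
\end{theo}

In particular, the single group $\Cr_5$ contains nonlinearizable elements of every prime order. For involutions, the bound $n\ge 3$ is optimal, by \cite{BP}. We are not aware of earlier examples of nonlinearizable elements of unbounded prime order in a fixed Cremona group, or of stably linearizable nonlinearizable elements of any prime order.

The next theorem covers all nontrivial solvable groups and all symmetric groups $\mathfrak S_k$, $k\ge 2$.

\begin{theo}
\label{thm:general}
Let $G$ be a finite group with $G\ne[G,G]$, and let $n\ge 2|G|+2$. There is a faithful action of $G$ on a smooth projective rational $n$-fold $X$ which is not linearizable, while $X\times\bP^2$ is linearizable.
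\end{theo}

The main steps are:
\begin{itemize}
\item an invariant of cyclic actions, localized at the birational class of a divisor, whose torsion detects nonlinearizability for all orders $m\ge 7$ (Sections~\ref{sect:defn} and~\ref{sect:relations});
\item the rationality of $S\times\bP^2$, for the quartic del Pezzo surfaces $S$ shown to be stably rational in \cite{TZ} (Section~\ref{sect:dp4});
\item constructions of actions by fiber products, analyzed by specialization (Section~\ref{sect:appl}).
\end{itemize}
We use one result proved with quantum cohomology, the theorem of Gong and Xu on cubic threefolds \cite{GX}; Remark~\ref{rema:classical} says what remains without it. Perfect groups are not treated here. Neither are odd orders in ranks $3$ and $4$, apart from Example~\ref{exam:cubic4}.

\section{Generalities}
\label{sect:gen}

\subsection*{Notation}
Varieties are irreducible, and defined over $\bC$ unless stated otherwise. We write $\sim$ for birationality and $\sim_G$ for its equivariant version. Varieties given by equations or as fiber products are replaced by smooth projective equivariant models when needed. In a product $X\times\bP^r$ the action on $\bP^r$ is trivial, unless one is specified. The No-Name Lemma says that a $G$-vector bundle of rank $r$ over a variety $X$ with faithful action is $G$-birational to $X\times\bP^r$.

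\subsection*{Ruledness}
A variety is \emph{$r$-ruled} if it is birational to $X'\times\bP^r$ for some $X'$, and \emph{ruled} if it is $1$-ruled. A point is not uniruled.

\begin{lemm}
\label{lemm:ruled}
Let $X\dashrightarrow E$ be dominant, with $E$ not uniruled. If $X\sim X'\times\bP^r$, then $\bC(E)\subseteq\bC(X')$. In particular, if $Y$ is not $r$-ruled, then neither is $Y\times E$.
\end{lemm}

\begin{proof}
The map to $E$ contracts the general $\bP^r$, since otherwise $E$ would be covered by rational curves. For the second statement, restrict to a general fiber over $E$.
\end{proof}

The following is the simplest case of incompressibility of divisorial symbols \cite{KT-rep}.

\begin{lemm}
\label{lemm:incomp}
Let $G$ act faithfully on a smooth variety $X$, of dimension at least $2$. Suppose that a nontrivial subgroup $H$ fixes pointwise a prime divisor $X_0$ that is not ruled. Then every smooth projective $X'\sim_GX$ contains an $H$-fixed divisor birational to $X_0$. In particular, the action is not linearizable.
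\end{lemm}

\begin{proof}
Exceptional divisors over a smooth variety are ruled, by Abhyankar's theorem \cite[Theorem VI.1.2]{Kol}. So the center of $X_0$ on $X'$ is a divisor. Fixed divisors in $\bP(V)$ are hyperplanes.
\end{proof}

\subsection*{Specialization}
Let $M$ be a variety and $f_1,f_2\in\bC(M)$ algebraically independent functions. We pass to a smooth projective model on which they define a morphism to $\bP^1\times\bP^1$, choose general $c_1,c_2\in\bC$, and put
$$
M_{i}=\{f_i=c_i\},\quad M_{12}=M_1\cap M_2,\quad
M^\tau=\{(f_1-c_1)(f_2-c_2)=\tau\}.
$$
We assume that $M^\tau$ is irreducible for general $\tau$, as it will be in all applications. In the free abelian group on birational classes of varieties, set
$$
\vol=[M_1]+[M_2]-[M_{12}\times\bP^1],
$$
where a disconnected scheme counts as the sum of its components. \emph{Very general} $\tau$ means $\tau$ outside a countable subset of $\bC$. As in \cite{NO}, we look for terms of $\vol$ that cannot cancel.

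\begin{lemm}
\label{lemm:spec}
\
\begin{enumerate}
\item If a class that is not $r$-ruled has nonzero coefficient in $\vol$, then $M^\tau$ is not $r$-ruled, for very general $\tau$.
\item If $\vol$ has a negative coefficient, then each birational class contains $M^\tau$ for at most countably many $\tau$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \cite{KoT}, there is a homomorphism from the free abelian group on birational classes over $\bC((\tau))$ to the one over $\bC$, with the following property. If a regular projective model has simple normal crossing special fiber, with strata $D_J$, then the generic fiber is sent to
$$
\sum_{J\ne\emptyset}(-1)^{|J|-1}[D_J\times\bP^{|J|-1}].
$$
Thus an $r$-ruled class goes to a combination of $r$-ruled classes, and a constant variety $N$ goes to $[N]$.

By generic smoothness, the total space of the family $M^\tau$ is smooth along $\tau=0$, where the fiber is the reduced normal crossing divisor $M_1\cup M_2$. So the generic fiber is sent to $\vol$. The same holds over $\bC((\tau^{1/e}))$: resolving the base change inserts a chain of $e-1$ $\bP^1$-bundles over $M_{12}$, and the new terms cancel.

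Choose a countable algebraically closed field $k_0$ over which all the data are defined, including a given variety $N$ in case (2). If $\tau_0\in\bC\setminus k_0$, a $k_0$-isomorphism $\bC\cong\overline{\bC(\tau)}$ identifies $M^{\tau_0}$ with the geometric generic fiber. An $r$-ruling of this fiber, or a birational map to $N$, is defined over some $\bC((\tau^{1/e}))$. Both claims follow.
\end{proof}

\section{Divisor-localized invariants}
\label{sect:defn}

Let $G$ be cyclic of order $m\ge 2$, with a fixed generator $g$. Fix a variety $D$ of dimension $n-1$ that is \emph{not $2$-ruled}.

\subsection*{Weights}
For $m$-th roots of unity $\xi,\eta\ne1$, put
$$
h(\xi,\eta)=\frac1{(1-\xi)(1-\eta)}.
$$
This is the local term of the holomorphic Lefschetz formula for a surface. We have
\begin{align}
h(\xi,\eta)&=h(\xi,\eta/\xi)+h(\eta,\xi/\eta),\qquad \xi\ne\eta, \label{eqn:blow}\\
h(\xi,\eta)+h(\xi^{-1},\eta)&=(1-\eta)^{-1}. \label{eqn:inverse}
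\end{align}
Let
$$
\Lambda_m\subset\bR
$$
be the subgroup generated by the numbers $h(\xi,\xi^{-1})$, where $\xi$ runs over the primitive $m$-th roots of unity.

\subsection*{The class of the action}
Let $X$ be a smooth projective $n$-fold with faithful $G$-action. A component $F$ of $X^G$, of codimension $c$, is \emph{$D$-relevant} if
$$
F\times\bP^{c-1}\sim D.
$$
This forces $c\le 2$. We put $h(F)=h(\xi,\eta)$ if $c=2$ and $g$ acts on the normal bundle with eigenvalues $\xi,\eta$. We put $h(F)=h(\xi,\xi)$ if $c=1$ and the eigenvalue is $\xi$. Define
$$
I_D(X)=\sum_{F\ D\text{-relevant}}h(F)\in\bC/\Lambda_m.
$$
We also need a relative version. Given an equivariant morphism $\pi\colon X\to E$ to a projective $G$-variety and a closed subvariety $E_0\subseteq E$, let $I_{D,E_0}(X)$ be the sum restricted to those $F$ with $\pi(F)=E_0$.

\begin{exam}
\label{exam:basic}
If $n\ge3$, then $I_D(\bP(V))=0$, since fixed components are linear subspaces and $D$ is not rational. Both invariants vanish on every product $X'\times\bP^2$.

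Let $D$ be smooth and projective, and let $g$ act on $X=D\times\bP^1$ through multiplication by a primitive $m$-th root of unity $\zeta$ on $\bP^1$. Then
$$
I_D(X)=h(\zeta,\zeta)+h(\zeta^{-1},\zeta^{-1})=1-2h(\zeta,\zeta^{-1})=1\in\bC/\Lambda_m.
$$
\end{exam}

The last class comes from the element $[1,0]+[-1,0]$ of the symbols group $\mathcal B_2(\bZ/m\bZ)$ of \cite{KPT}. That element is torsion \cite[Proposition 3.2]{HKT}, and for primes $m\ge 7$ it is killed by $(m^2-1)/24$ \cite[Theorem 2.1]{KT-arith}. We need a nonvanishing statement.

\begin{prop}
\label{prop:nonzero}
If $m\ge 7$, then $1\notin\Lambda_m$.
\end{prop}

\begin{proof}
The generators of $\Lambda_m$ are
$$
h_a=\frac1{4\sin^2(\pi a/m)}=\frac{m^2}{4\pi^2}\sum_{k\in a+m\bZ}\frac1{k^2},
\qquad a\in(\bZ/m\bZ)^\times/\{\pm1\}.
$$
They are the Galois conjugates of $h_1$ in the real cyclotomic field. For every even Dirichlet character $\chi$ modulo $m$,
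$$
\sum_a\chi(a)h_a=\frac{m^2}{4\pi^2}L(2,\chi)\ne0.
$$
Hence the group determinant $\det(h_{ab^{-1}})$ is nonzero, and the $h_a$ are linearly independent over $\bQ$. The trivial character gives
$$
1=\frac{24}{J}\sum_ah_a,\qquad\text{where}\quad J=m^2\prod_{p\mid m}(1-p^{-2})\in\bZ.
$$
Since $J>6m^2/\pi^2>24$, the coefficient $24/J$ is not an integer.
\end{proof}

\section{Blow-up relations}
\label{sect:relations}

\begin{theo}
\label{thm:invariance}
If $X\sim_GX'$, then $I_D(X)=I_D(X')$. If the birational map commutes with equivariant morphisms to $E$, then $I_{D,E_0}(X)=I_{D,E_0}(X')$.
\end{theo}

\begin{proof}
We apply equivariant weak factorization \cite[Theorem 0.3.1]{AKMW}. Each intermediate model has a morphism to $X$ or to $X'$, hence to $E$ in the relative case. So we may assume that $X'\to X$ is the blow-up of a smooth invariant center $Z$, of codimension at least $2$.

A component of $X^G$ not contained in $Z$ has a strict transform with the same birational class, the same normal eigenvalues, and the same image in $E$. The other components of $X^G$ are components of $Z^G$. The other components of $(X')^G$ are the projective bundles
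$$
F'=\bP(N_\xi)\to W,
$$
where $W$ is a component of $Z^G$ and $N_\xi\subseteq N_{Z/X}|_W$ is the eigenbundle of an eigenvalue $\xi\ne1$. Here $F'$ and $W$ have the same image in $E$, and
$$
F'\times\bP^{\operatorname{codim}F'-1}\sim W\times\bP^{\operatorname{codim}W-1}.
$$
As $D$ is not $2$-ruled, the sums are affected only by those $W$ that have codimension $2$ in $X$ and satisfy $W\times\bP^1\sim D$. Such a $W$ is a component of $Z$. Let $\xi,\eta$ be the eigenvalues on its normal bundle.

\medskip
\noindent{\bf Case (1)}: one eigenvalue is trivial, say $\eta=1$. Then $\xi$ is primitive, and $W$ lies in a fixed divisor. The blow-up creates one fixed copy of $W$, with weight $h(\xi,\xi^{-1})\in\Lambda_m$.

\medskip
\noindent{\bf Case (2)}: $\xi=\eta\ne1$. The component $W$ is replaced by the exceptional divisor over it. Both have weight $h(\xi,\xi)$.

\medskip
\noindent{\bf Case (3)}: $1,\xi,\eta$ are distinct. The component $W$ is replaced by two copies of $W$, with eigenvalues $(\xi,\eta/\xi)$ and $(\eta,\xi/\eta)$. We conclude by \eqref{eqn:blow}.
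\end{proof}

\section{Quartic del Pezzo surfaces}
\label{sect:dp4}

To make use of Example~\ref{exam:basic}, we need varieties $D$ that are not $2$-ruled, with $D\times\bP^1$ rational.

\subsection*{Two stabilizations}
Let $S$ be a quartic del Pezzo surface over a field $K$ of characteristic zero. Over $\bar K$, it has ten pencils of conics $F_j^\pm$, $j=1,\dots,5$, with $F_j^++F_j^-=-K_S$.

\begin{prop}
\label{prop:two}
Suppose that $S(K)\ne\emptyset$, and that each element of the Galois group of $K$ acts on the first three pairs of pencils by
\begin{equation}
\label{eqn:galois}
F_i^{\epsilon}\mapsto F_{\sigma(i)}^{\epsilon\cdot\operatorname{sgn}(\sigma)},\qquad i=1,2,3,
\end{equation}
for some $\sigma\in\mathfrak S_3$. Then $S\times\bP^2$ is $K$-rational.
\end{prop}

Condition \eqref{eqn:galois} holds for the four types $I_0,\dots,I_3$ listed in \cite[Proposition 4.1]{TZ}. Stable rationality of these surfaces is due to Tschinkel and Zhang, with $\bP^{11}$ in place of $\bP^2$. For type $I_0$ it goes back to \cite{BCSS}, and the bound $2$ to \cite{SB}. Like \cite{BCSS} and \cite{TZ}, we use a torsor under a torus. We recall an announcement by T.~Rudd of the bound $2$, through a quotient of the universal torsor, but cannot supply a reference; we claim no priority for the proposition.

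\begin{proof}
\emph{Step 1: lines.} Each line on $S_{\bar K}$ lies in a fiber of exactly one pencil from each pair, and so has a sign vector $\epsilon\in\{\pm\}^5$. After possibly exchanging $F_5^+$ and $F_5^-$, the lines correspond to the sixteen vectors with product $+$. The class of a line is
$$
-\tfrac14K_S+\tfrac12\sum_j\epsilon_je_j,\qquad e_j=\tfrac12(F_j^+-F_j^-).
$$
Two lines whose vectors agree only in position $j$ form a fiber of $F_j^{\epsilon_j}$.

The twelve lines whose first three signs are not all equal form four triples $a,b,c,d$, with last two signs $++$, $--$, $+-$, $-+$, respectively. The Galois group permutes the triples through a $2$-group. Let $\ell_{v,i}$ be the line in the triple $v$ for which $\epsilon_i$ is the minority sign among $\epsilon_1,\epsilon_2,\epsilon_3$. Then:
\begin{itemize}
\item $\ell_{v,i}-\ell_{v,k}$ has class $e_i-e_k$ for $v=a,b$, and $e_k-e_i$ for $v=c,d$;
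\item for $vv'=ac,\,ad,\,bc,\,bd$, the three divisors $\ell_{v,i}+\ell_{v',i}$ are fibers of $F_4^+$, $F_5^+$, $F_5^-$, $F_4^-$, respectively.
\end{itemize}

\emph{Step 2: a torsor.} Let $\mathsf D$ be the group of divisors supported on the twelve lines, with coefficients summing to zero on each triple. Taking classes gives an exact sequence of Galois lattices, with a dual sequence of tori:
$$
0\to\mathsf D_0\to\mathsf D\to\mathsf A\to0,\qquad 1\to T\to\bT\to\bT_0\to1.
$$
Here $\mathsf A$ has basis $e_1-e_2$, $e_3-e_1$. Since $S$ is unirational \cite{Man}, we can choose a general point $s_0\in S(K)$. Each element of $\mathsf D_0$ is the divisor of a unique function with value $1$ at $s_0$. These functions define a $K$-morphism $S^\circ\to\bT_0$ on the complement of the lines. Let
$$
W=S^\circ\times_{\bT_0}\bT,
$$
a $T$-torsor over $S^\circ$.

Over the field of definition of the triple $a$, the divisors supported on this triple split the sequence of lattices. So the class of $W$ in $\rH^1(K(S),T)$ is killed by a power of $2$. Over an extension of degree dividing $3$, the permutations $\sigma$ lie in a group of order $2$, say $\langle(23)\rangle$. By \eqref{eqn:galois}, the Galois group then permutes the above basis of $\mathsf A$. So the class is also killed by $3$, by Hilbert's Theorem 90, and hence vanishes. Tori of dimension $2$ are rational \cite{Vos}. Thus $W\sim S\times\bP^2$ over $K$.

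\emph{Step 3: equations.} Over $\bar K$, the torus $\bT$ is the open orbit in $(\bP^2)^4$. We denote points of the four factors by $a=(a_1:a_2:a_3)$, and so on. Put $\mathbf 1=(1,1,1)$, and write $\circ$ for the coordinatewise product. The characters $a_ic_i/a_kc_k$ lie in $\mathsf D_0$ and define the pencil $F_4^+$, and similarly for the other three pairs. Since $F_4^+$ and $F_5^+$ give a birational map to $\bP^1\times\bP^1$, the map $W\to\bT$ is birational onto its image.

Three members of a pencil satisfy a linear relation. So on $W$ we have
\begin{equation}
\label{eqn:cycle}
\lambda_{ac}(a\circ c)=\lambda_{bc}(b\circ c)=\lambda_{ad}(a\circ d)=\lambda_{bd}(b\circ d)=0,
\end{equation}
where the $\lambda_{vv'}$ are linear forms with all coefficients nonzero. They vanish at $\mathbf 1$, because $(s_0;\mathbf 1,\mathbf 1,\mathbf 1,\mathbf 1)\in W$. If the three fibers are cut out by sections with sum zero, then the coefficients of $\lambda_{vv'}$ are the values of these sections at $s_0$. As the four pencils are distinct and $s_0$ is general, no two of the four forms are proportional.

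Consequently, \eqref{eqn:cycle} determines $c$ and $d$ for $(a,b)$ near $(\mathbf 1,\mathbf 1)$. Since $\dim W=4$, the pair $(a,b)$ gives a birational map $W_{\bar K}\dashrightarrow\bP^2\times\bP^2$.

\emph{Step 4: projection.} Projecting each factor from $\mathbf 1$, we get a Galois equivariant map $(\bP^2)^4\dashrightarrow(\bP^1)^4$. Let $K_4\subset K_{12}$ be the \'etale algebras of the four triples and the twelve lines. Over $K$, the target is the Weil restriction of the projective line $\bP(K_{12}/K_4)$ over $K_4$, so it is rational. It remains to show that the projection is generically injective on $W_{\bar K}$.

Fix a point of $(\bP^1)^4$, represented by vectors $a',b',c',d'$. Points over it can be written as $a=\alpha_a\mathbf 1+a'$, and so on. The first equation of \eqref{eqn:cycle} becomes
$$
\alpha_a\lambda_{ac}(c')+\alpha_c\lambda_{ac}(a')+\lambda_{ac}(a'\circ c')=0,
$$
and the others are similar. This is a linear system in the four unknowns $\alpha_v$. As the forms vanish at $\mathbf 1$, its determinant is, up to sign,
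$$
\lambda_{ac}(a)\lambda_{bc}(c)\lambda_{bd}(b)\lambda_{ad}(d)-
\lambda_{ac}(c)\lambda_{bc}(b)\lambda_{bd}(d)\lambda_{ad}(a).
$$
We check that it is not identically zero, as a function of $(a,b)$. Take $a$ general on the line $\lambda_{ac}=0$, and $b$ general. The first product vanishes, and $\lambda_{bc}(b)\lambda_{ad}(a)\ne0$. The point $c$ is general on the line $\lambda_{ac}(a\circ\cdot)=0$, which differs from $\lambda_{ac}=0$ because $a\ne\mathbf 1$. The point $d$ is general on the line $\lambda_{ad}(a\circ\cdot)=0$, which differs from $\lambda_{bd}=0$ because it does not contain $\mathbf 1$. So the second product is nonzero.
\end{proof}

\subsection*{A cubic threefold}
Following \cite[Proposition 5.1]{TZ}, consider the smooth cubic surface $S_\beta$ over $\bC(\beta)$ with affine equation
\begin{equation}
\label{eqn:cubic}
(x-2)y^2+3(x+2)z^2=x^3-3x-\beta.
\end{equation}
The conic bundle given by $x$ is residual to a line. Contracting this line gives a quartic del Pezzo surface with a rational point. Its pencils of conics correspond to the components of the five singular fibers. Let $\rho_1,\rho_2,\rho_3$ be the roots of the right side, and put $d_i=\rho_{i+1}-\rho_{i+2}$, with indices modulo $3$. Then $d_i^2=3(4-\rho_i^2)$, so the fiber over $\rho_i$ has components
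$$
(\rho_i-2)y\pm d_iz=0.
$$
Thus \eqref{eqn:galois} holds, and $S_\beta\times\bP^2$ is rational over $\bC(\beta)$.

Setting $\beta=s^3$, we obtain the smooth cubic threefold $Y\subset\bP^4$ of loc.\ cit. It is not rational \cite{CG}, and more is true.

\begin{theo}[{Gong--Xu \cite[Theorem 1.1]{GX}}]
\label{thm:GX}
The product of a smooth complex cubic threefold with $\bP^1$ is not rational.
\end{theo}

Since unirational surfaces are rational, $Y$ is not ruled and $Y\times\bP^1$ is not $2$-ruled.

For a variety $B$ and a nonconstant $f\in\bC(B)$, let $Y(B,f)$ be the fiber product of $Y$ and $B$ defined by $s=f$. If $G$ acts on $B$ and $f$ is invariant, then
\begin{equation}
\label{eqn:stable}
Y(B,f)\times\bP^2\sim_GB\times\bP^4,\qquad\text{over }B.
\end{equation}
The construction of Section~\ref{sect:gen}, applied to $M=Y\times B$ with the functions $s$ and $f$, gives $M^\tau=Y(B,f^\tau)$, where $f^\tau=c_1+\tau/(f-c_2)$. If $E$ is a general fiber of $f$, then
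\begin{equation}
\label{eqn:vol}
\vol=[\bP^2\times B]+[Y\times E]-[\bP^3\times E].
\end{equation}

\begin{lemm}
\label{lemm:Yd}
Let $d\ge1$, let $f$ be a general pencil of hypersurfaces of degree $d+1$ in $\bP^d$, and put $Y_d=Y(\bP^d,f^\tau)$, with $\tau$ very general. Then:
\begin{enumerate}
\item $Y_d$ is not ruled, and $Y_d\times\bP^2$ is rational;
\item $Y_d\times\bP^1$ is not $2$-ruled, and runs through uncountably many birational classes as $\tau$ varies.
\end{enumerate}
\end{lemm}

\begin{proof}
The fiber $E$ has trivial canonical class; it consists of two points if $d=1$. By Lemma~\ref{lemm:ruled}, the components of $Y\times E$ are not ruled, and those of $Y\times E\times\bP^1$ are not $2$-ruled. Apply \eqref{eqn:stable}, \eqref{eqn:vol}, and Lemma~\ref{lemm:spec}, with $B=\bP^d$ and with $B=\bP^d\times\bP^1$.
\end{proof}

\section{Applications}
\label{sect:appl}

\subsection*{Involutions}
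We start with threefolds, where the obstruction of \cite{KTT} applies to covers of the varieties of \cite{BCSS}.

Let $R$ be a general polynomial of degree $e\ge3$. Define rational functions $\theta$ and $\beta$ by
$$
\theta(r)=R(r)/R(-r),\qquad \beta(r^2)=\theta(r)+\theta(r)^{-1},
$$
and put $P(x,s)=x^3-3x-\beta(s)$. For $m=2k$, consider the rational threefold
\begin{equation}
\label{eqn:three}
uv=P(x,w^m),
\end{equation}
with the action of $G=\bZ/m\bZ$ generated by
$$
g\colon(u,v,x,w)\mapsto(v,u,x,\zeta w),
$$
where $\zeta$ is a primitive $m$-th root of unity.

\begin{prop}
\label{prop:three}
The action on the threefold $X$ given by \eqref{eqn:three} is not linearizable, and $X\times\bP^2$ is linearizable. Varying $R$ gives uncountably many conjugacy classes of subgroups of $\Cr_3$.
\end{prop}

\begin{proof}
The invariants $s=w^m$, $y=(u+v)/2$, and $z=(u-v)/2w^k$ satisfy
\begin{equation}
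\label{eqn:chatelet}
y^2-sz^2=P(x,s).
\end{equation}
Thus $X$ is the pullback to the $w$-line of this surface over $\bC(s)$. The cubic $P$ is irreducible. Its discriminant $-27(\theta-\theta^{-1})^2$ is $s$ times a square, since $\theta-\theta^{-1}$ is odd in $r$. By \cite{SB}, improving on \cite{BCSS}, the product of such a surface with $\bP^2$ is rational over the ground field. So $X\times\bP^2\sim_G\bA^1_w\times\bP^4$.

Let $C$ be the smooth projective model of the curve $P(x,w^m)=0$, and $\sigma$ its automorphism $w\mapsto\zeta w$. Via $x=\rho+\rho^{-1}$, it is the triple cover $\rho^3=\theta(w^k)$, of genus $2ek-2\ge4$. Being trigonal, it is not hyperelliptic.

Choose a smooth projective equivariant model $B$ of the $(x,w)$-plane on which the components of odd multiplicity of the divisor of $P(x,w^m)$ form a smooth curve $\Delta$. It consists of $C$ and rational curves. Then \eqref{eqn:three} defines a smooth equivariant conic bundle $X\to B$ with discriminant $\Delta$. The fiber over $c\in\Delta$ consists of the lines $\ell_c=\{u=0\}$ and $\ell'_c=\{v=0\}$. Contracting the $\ell_c$ presents $X$ as the blow-up of a $\bP^1$-bundle over $B$ along a copy of $\Delta$. Hence the family $\ell_c$ identifies $\JJ(C)$ with $\IJ(X)$, with their polarizations.

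We now argue as in \cite[Example 6.3]{KTT}. The class of $\ell_c+\ell'_c$ is constant and $g(\ell_c)=\ell'_{\sigma(c)}$, so $g$ acts on $\JJ(C)$ by $-\sigma$. The automorphism group of the polarized Jacobian is $\Aut(C)\times\{\pm1\}$, so this action does not come from $C$. The corresponding symbol of the $C$-localized Burnside group enters no blow-up relation. By \cite[Theorem 4.1]{KTT}, the action is not linearizable, and its conjugacy class determines $C$. The branch points of the triple cover, and hence the curves $C$, vary in moduli.
\end{proof}

\subsection*{Cyclic groups of order at least $7$}

\begin{prop}
\label{prop:large}
Let $m\ge7$, $n\ge5$, and $D=Y_{n-4}\times\bP^1$. Let $G=\bZ/m\bZ$ act on $X=D\times\bP^1$ faithfully through the last factor. Then $X$ is a rational $n$-fold, the action is not linearizable, and $X\times\bP^1$ is linearizable. Varying $\tau$ gives uncountably many conjugacy classes of subgroups of $\Cr_n$.
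\end{prop}

\begin{proof}
By Lemma~\ref{lemm:Yd}, $D\times\bP^1$ is rational. So $X$ is rational, and $X\times\bP^1$ is $G$-birational to $\bP^n\times\bP^1$, with $G$ acting on the second factor. The same lemma shows that $D$ is not $2$-ruled. By Example~\ref{exam:basic} and Proposition~\ref{prop:nonzero}, $I_D(X)\ne0$, for any choice of generator. On the other hand, $I_D$ vanishes on linear actions, and on $D'\times\bP^1$ if $D'\not\sim D$. Apply Theorem~\ref{thm:invariance}.
\end{proof}

Here $X/G$ is rational, and so is the twist of $X$ by any $G$-torsor. Thus these actions are coarsely linearizable, in the sense of \cite{KT-notions}.

\subsection*{Cyclic groups of order at most $6$}
For these orders we use rational surfaces with a fixed curve of genus one.

\begin{lemm}
\label{lemm:pencils}
For $2\le m\le6$ there are a faithful diagonal action of $G=\bZ/m\bZ$ on $B=\bA^3_{x,y,t}$ and an invariant function $w\in\bC(B)$ such that:
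\begin{enumerate}
\item a nontrivial subgroup fixes the plane $B_0=\{t=0\}$ pointwise, and $w$ restricts to a pencil of curves of genus one on $B_0$;
\item the generic fiber $\Sigma$ of $w$ is rational over $\bC(w)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\omega$ be a primitive cube root of unity, and $\alpha$ a root of $\alpha^2-3\alpha+1$. For $m\le5$, let $G$ act on $t$ only. For $m=6$, let it act by $(x,y,t)\mapsto(\omega x,y,-t)$. We define $w$ by the following equations, each linear in $w$:
$$
\begin{array}{c|l}
m&\Sigma\\ \hline
2,\,6& y^2-t^2=x^3+w\\
3& t^3-x^3=y(y-1)(y-w)\\
4& t^4=y^2+(x+w)(y-x^2)\\
5& ((5\alpha-2)w-1)\,t^5=y^2+xy-x^3+w(xy+y-x^2)
\end{array}
$$
Setting $t=0$ gives smooth plane cubics over $\bC(w)$. The last two are the Tate normal forms for points of order $4$ and $5$. This proves (1).

For $m=2,6$, statement (2) is clear. For $m=3$, the smooth cubic surface $\Sigma$ contains the skew lines $\{t=x,\,y=0\}$ and $\{t=\omega x,\,y=1\}$.

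For $m=4$, the substitution $y=x^2-\lambda(x-t)(x-it)$ turns $\Sigma$ into the conic
$$
\lambda(x-t)(x-it)+\lambda^{-1}(x+t)(x+it)=2x^2+x+w
$$
over $\bC(w,\lambda)$. Its quadratic part has discriminant $-2i(\lambda+\lambda^{-1}-2)^2$, a square. So the conic has rational points at infinity.

For $m=5$, the closure of $\Sigma$ in $\bP(1,1,2,3)$ is a del Pezzo surface of degree $1$. Substitution shows that it contains the $(-1)$-curve
$$
\ell\colon\quad x=t+\alpha t^2,\qquad y=t^2+(2\alpha-1)t^3.
$$
A generator $g$ fixes a curve of genus one and one further point. By the Lefschetz formula, it has trace $-2$ on the rank $8$ lattice $K_\Sigma^\perp$, so it has no invariants there. The five roots $r_i=g^i\ell+K_\Sigma$ therefore have sum zero, which gives $r_0\cdot r_1+r_0\cdot r_2=1$. Both terms lie in $\{-1,0,1\}$. Replacing $g$ by $g^2$ if necessary, we have $r_0\cdot r_1=1$ and $r_0\cdot r_2=0$. Then
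$$
r_0+\dots+r_j-K_\Sigma,\qquad j=0,1,2,3,
$$
are the classes of four disjoint $(-1)$-curves, each defined over $\bC(w)$. Contracting them gives a quintic del Pezzo surface with a rational point, which is rational \cite{Man}.
\end{proof}

\begin{prop}
\label{prop:small}
Theorem~\ref{thm:cyclic} holds for $2\le m\le6$ and $n\ge5$.
\end{prop}

\begin{proof}
Put $d=n-4$, and fix $Y_d$ as in Lemma~\ref{lemm:Yd}. Let $u\in\bC(Y_d)$ be the pullback of an affine coordinate on $\bP^d$; its general fiber $F$ is rationally connected. With $B$ and $w$ as in Lemma~\ref{lemm:pencils}, and new parameters $c_1,c_2,\tau$, put
$$
X=\{(u-c_1)(w-c_2)=\tau\}\subset Y_d\times B.
$$
The generic fiber of $X$ over $Y_d$ is a base change of $\Sigma$. So $X\sim Y_d\times\bP^2$ is a rational $n$-fold. By \eqref{eqn:stable}, $Y_d\times\bP^2$ is rational over $\bC(u)$. So $X\times\bP^2\sim_GB\times\bP^{d+3}$ is linearizable.

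Since $w$ is nonconstant on $B_0$, there is a unique prime divisor $X_0\subset X$ dominating $B_0$, and $X$ is smooth at its generic point. It is fixed by a nontrivial subgroup of $G$. It is the variety $M^\tau$ for $M=Y_d\times B_0$, and
$$
\vol=[F\times\bP^2]+[Y_d\times E]-[F\times E\times\bP^1],
$$
with $E$ a curve of genus one. The middle class is not ruled, by Lemma~\ref{lemm:ruled}. The other two are ruled and distinct. By Lemma~\ref{lemm:spec}, $X_0$ is not ruled for very general $\tau$, and runs through uncountably many birational classes. By Lemma~\ref{lemm:incomp}, the actions are not linearizable, and each conjugacy class accounts for only finitely many classes $[X_0]$.
\end{proof}

\begin{exam}
\label{exam:cubic4}
Setting $\beta=s^3+t^3$ in \eqref{eqn:cubic} gives a smooth cubic fourfold $X$ \cite[Proposition 5.1]{TZ}. Let $\bZ/3\bZ$ act on $t$. The equation of $X$ is the sum of a smooth cubic form in four variables and a binary cubic, so $X$ contains two disjoint planes and is rational. The fixed divisor is $Y$, so the action is not linearizable. Since $S_\beta\times\bP^2$ is rational over $\bC(\beta)$, the product $X\times\bP^2$ is linearizable.
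\end{exam}

\subsection*{Groups that are not perfect}
Let $\chi\colon G\to\mu_p$ be a surjective character, with $p$ prime. Let $V$ be a faithful representation, with $\dim V\ge2$, and $U$ a smooth projective model of $V/G$. Choose a semi-invariant $z\in\bC(V)^\times$ of weight $\chi$, and put $t=z^p\in\bC(U)$.

\begin{prop}
\label{prop:even}
If $p=2$, there are faithful actions of $G$ on rational varieties $X$ of dimension $\dim V+2$, with $X\times\bP^2$ linearizable and $X/G$ not ruled. The quotients $X/G$ run through uncountably many birational classes.
\end{prop}

\begin{proof}
Let $X_3$ be the smooth projective threefold of Proposition~\ref{prop:three}, with $m=2$, and let $G$ act on it through $\chi$. Let $f$ be a general pencil of sufficiently ample divisors on $U$. Its general member $E$ is not uniruled, and $t$ is not a square in $\bC(E)$, by Bertini's theorem. Consider
$$
M=(X_3\times V)/G,\qquad f_1=w/z,\quad f_2=f.
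$$
Then $M^\tau=X/G$, where $X\subset X_3\times V$ is given by $w=zf^\tau$. By \eqref{eqn:three}, $X$ is rational. It is the pullback to $V$ of the surface \eqref{eqn:chatelet} by the invariant function $s=t\cdot(f^\tau)^2$. So $X\times\bP^2\sim_GV\times\bP^4$.

The variety $M_1$ is rationally connected, while $M_2$ and $M_{12}$ dominate $E$. By Lemma~\ref{lemm:spec}, it suffices to show that $M_2$ is not ruled. We use the argument of \cite{BW}.

Over a dense open $E^\circ\subset E$, the map $M_2\to E$ is a fiber bundle with fiber $X_3$, whose monodromy is the involution $g$. Suppose that $M_2$ is ruled. By Lemma~\ref{lemm:ruled}, its generic fiber is birational over $\bC(E)$ to $S'\times\bP^1$, with $S'$ a geometrically rational surface. This product has trivial intermediate Jacobian. After shrinking $E^\circ$, weak factorization gives an isomorphism
$$
\IJ(M_2/E^\circ)\times\JJ(\cC_1)\cong\JJ(\cC_2)
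$$
of principally polarized abelian schemes, where $\cC_1,\cC_2$ are smooth families of possibly disconnected curves. By the uniqueness of the decomposition into indecomposable factors, $\IJ(M_2/E^\circ)$ is the Jacobian of a family of connected curves. By the Torelli theorem, these are all isomorphic to $C$. So the monodromy lies in $\Aut(C)$. But it contains $-\sigma$, a contradiction.
\end{proof}

\begin{prop}
\label{prop:odd}
If $p$ is odd, there is a faithful action of $G$ on a rational variety $X$ of dimension $\dim V+p+2$, with $X\times\bP^2$ linearizable and $X/G$ not $2$-ruled.
\end{prop}

\begin{proof}
\emph{Step 1: a pencil.} Consider
$$
B=\{x_1\cdots x_p=y^p-c^p\}\subset\bP^{p+1},\qquad w=\frac{c}{x_1+\dots+x_p}.
$$
Let $G$ act on $y$ by $\chi$ or by $\chi^{-1}$; we choose the sign in Step 3. Solving for $x_1$ in the chart $x_2=1$ shows that $B$ is $G$-birational to a representation, of dimension $p$.

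The generic fiber of $w$ is rational over $\bC(w)$. Indeed, normalize $\sum x_i=1$ and put $r_i=x_i/(y-\zeta^iw)$, with $\zeta$ a primitive $p$-th root of unity. The equations become
$$
r_1\cdots r_p=1,\qquad \sum_ir_i(y-\zeta^iw)=1,
$$
and the second is linear in $y$.

Let $B_0=\{y=0\}$, a fixed divisor. A general fiber of $w$ on $B_0$ is the hypersurface
$$
x_1\cdots x_p+w^p(x_1+\dots+x_p)^p=0
$$
in $\bP^{p-1}$. It is smooth where $c\ne0$, and its local equations elsewhere have the form $x_{i_1}\cdots x_{i_k}=c^p$. These singularities are toric and Gorenstein, hence canonical. As the canonical class is trivial, this fiber is not uniruled.

\emph{Step 2: the construction.} The unirational variety $U$ is simply connected. By purity, the order of $t$ along some prime divisor $\Delta\subset U$ is prime to $p$. Let $f$ be a general pencil of sufficiently ample divisors on $\bP^1_w\times U$, with general member $E$. Then $E$ and
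$$
E_0=E\cap(\bP^1\times\Delta)
$$
are irreducible and not uniruled, $E_0$ dominates $\bP^1_w$, and the order of $t|_E$ along $E_0$ is prime to $p$.

We view $f$ as an invariant function on $B\times V$, and put
$$
X=Y(B\times V,f^\tau),
$$
with $\tau$ very general. By \eqref{eqn:stable}, $X\times\bP^2$ is linearizable. By Step 1,
$$
X\sim Y(\bP^1\times V,f^\tau)\times\bP^{p-1},
$$
which is rational because $p-1\ge2$.

Let $Q=(B\times V)/G$, so that $X/G=Y(Q,f^\tau)$. The general fiber $Q_E$ of $f$ on $Q$ dominates $E$. By \eqref{eqn:vol} and Lemma~\ref{lemm:spec}, it suffices to show that $Y\times Q_E$ is not $2$-ruled, for one of the two signs.

\emph{Step 3: the obstruction.} Let $\widetilde E\to E$ be a smooth projective $\mu_p$-equivariant model of the cover given by $t^{1/p}$. Over $E_0$ it has a fixed divisor $\widetilde E_0\sim E_0$. Let $\eta$ be the eigenvalue of a generator of $\mu_p$ on its normal bundle. Replace $B$ by a smooth projective equivariant model on which $w$ is a morphism. The base change of $Y\times Q_E$ to $\widetilde E$ is birational to
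$$
N=Y\times(B\times_{\bP^1}\widetilde E),
$$
with the diagonal action of $\mu_p$. We choose a smooth projective model of $N$ without changing it over the regular values of $w\colon B\to\bP^1$.

Suppose that $Y\times Q_E$ is $2$-ruled. By Lemma~\ref{lemm:ruled}, it is $2$-ruled over $E$. Then $N$ is $\mu_p$-birational over $\widetilde E$ to a product $N'\times\bP^2$. By Theorem~\ref{thm:invariance},
\begin{equation}
\label{eqn:vanish}
I_{D,\widetilde E_0}(N)=0
\end{equation}
for every $D$ that is not $2$-ruled.

The fixed components of $N$ with image $\widetilde E_0$ are birational to $Y\times F$, where $F$ runs over the components of $B^{\mu_p}\times_{\bP^1}\widetilde E_0$ that dominate $\widetilde E_0$. None is a divisor. Those of codimension $2$ come from fixed divisors of $B$, and have normal eigenvalues $(\xi_F,\eta)$. One of them is given by $F_0=B_0\times_{\bP^1}\widetilde E_0$. This variety is not uniruled, since neither $\widetilde E_0$ nor the general fiber over it is uniruled. By Theorem~\ref{thm:GX} and Lemma~\ref{lemm:ruled},
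$$
D=Y\times F_0\times\bP^1
$$
is not $2$-ruled. We get
$$
I_{D,\widetilde E_0}(N)=\sum_Fh(\xi_F,\eta),
$$
a sum of $\nu\ge1$ terms. Changing the sign in Step 1 inverts each $\xi_F$ and changes nothing else. By \eqref{eqn:inverse}, the sums for the two signs add up to $\nu/(1-\eta)$. This number is not real, since $p$ is odd. As $\Lambda_p\subset\bR$, the vanishing \eqref{eqn:vanish} fails for at least one sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take for $V$ the regular representation plus trivial summands. For every $n\ge2|G|+2$, Propositions~\ref{prop:even} and~\ref{prop:odd} give a rational $n$-fold $X$, with $X\times\bP^2$ linearizable and $X/G$ not $2$-ruled.

Suppose that $X\sim_G\bP(W)$. Write $W=W_0\oplus W_1$, where $W_0$ contains each irreducible constituent of $W$ exactly once. Then $G$ acts faithfully on $\bP(W_0)$, and $\dim W_0\le|G|$, so $\dim W_1\ge2$. The No-Name Lemma, applied to the projection from $\bP(W_1)$, gives
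$$
X\sim_G\bP(W_0)\times\bP^{\dim W_1}.
$$
Hence $X/G$ is $2$-ruled, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cyclic}]
For $n\ge5$, combine Propositions~\ref{prop:large} and~\ref{prop:small}. For even $m$ and $n=3$, use Proposition~\ref{prop:three}. For even $m$ and $n=4$, use Proposition~\ref{prop:even} with $\dim V=2$; the quotient of a linear action of a cyclic group is toric, hence rational.
\end{proof}

\begin{rema}
\label{rema:classical}
Among the results of this section, only Propositions~\ref{prop:large} and~\ref{prop:odd} rely on Theorem~\ref{thm:GX}. If $Y\times\bP^1$ were rational, the proof of Proposition~\ref{prop:large} would apply to $D=Y$ and give an example in $\Cr_4$. So the existence, for every $m\ge2$, of a stably linearizable nonlinearizable element of order $m$ in a Cremona group of rank at most $5$ does not depend on quantum cohomology.
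\end{rema}

\end{document}
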